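\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A multiplicity result without symmetry]{A Berestycki--Lions type multiplicity result without symmetry and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $-\dv(\nabla A(\nabla u))=g(u)$ in $\R^N$, $N\ge2$, has solutions at infinitely many energy levels when $A$ is a uniformly convex integrand and $g$ is a continuous nonlinearity of Berestycki--Lions type. The operator need not be invariant under any rotation or reflection, and $g$ need not be odd. The proof combines a linking of functions with many positive and negative bumps with an arithmetic argument that takes the place of compactness. The result applies to anisotropic problems with different growth in each direction.
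\end{abstract}

\maketitle

\section{Introduction}

Much of the variational theory of elliptic equations in the whole space has grown out of the problem
\begin{equation}\label{BL}
-\Delta u=g(u)\quad\mbox{in }\R^N .
\end{equation}
For $N\ge3$, Berestycki and Lions \cite{BL1} found a positive solution under nearly optimal conditions: $g(s)/s$ stays between two negative constants near $0$, the growth of $g$ is subcritical, and $G(s)=\int_0^sg$ is positive somewhere. In their second paper \cite{BL2} they found infinitely many solutions for odd $g$. The planar case is treated in \cite{BGK}, and minimax proofs are given in \cite{JT,HIT}. All these solutions are radial.

Nonradial solutions were obtained in other symmetry classes by Bartsch and Willem \cite{BW}, Mederski \cite{Me}, and Ji and Luo \cite{JL}. Musso, Pacard and Wei \cite{MPW} built dihedrally symmetric solutions from many copies of a nondegenerate radial ground state, and with Ao \cite{AMPW} they built planar solutions with no symmetry. Recently Teng and Wang \cite{TW} carried out the dihedral construction in $\R^3$ without nondegeneracy. They also report a result of Jing, Liu and Liu that covers every $N\ge2$ and nonodd $g$.

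Another line of work replaces the Laplacian. Nonhomogeneous, rotation invariant operators are studied in \cite{ADP,PW}. Alves, Duarte and Souto \cite{ADS} extracted an abstract minimization principle from \cite{BL1}, with the aim of reaching equations such as
\begin{equation}\label{aniso}
-\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big)=g(u)\quad\mbox{in }\R^N .
\end{equation}
Their principle concerns one solution. This leaves the following question: \emph{does the multiplicity theorem of Berestycki and Lions survive when the operator is not invariant under rotations?}

The methods above do not answer it, since they use rotations either to gain compactness or to describe the bumps. Radial functions cannot be recovered by rearrangement.\footnote{The coordinatewise inequality in \cite[Lemma 5.2]{ADS} fails for $u(x)=w(\eps x_1,x_2/\eps,x_3,\dots,x_N)$ with $w$ radial and decreasing, because $u^*=w$ and $\|\partial_1u\|_p=\eps\|\partial_1w\|_p$. We use no result of \cite{ADS}.} The gluing method for periodic problems \cite{CZR} needs isolated critical points, which translation invariance excludes. We know of no multiplicity theorem for autonomous anisotropic equations, apart from cases that reduce to an ordinary differential equation or have solutions with disjointly supported translates.

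We answer the question for the problem
$$
-\dv\big(\nabla A(\nabla u)\big)=g(u)\quad\mbox{in }\R^N,\qquad N\ge2. \eqno{(P)}
$$
Let $2^*=2N/(N-2)$ if $N\ge3$, and let $2^*$ be any fixed number larger than $2$ if $N=2$. Fix finitely many vectors $b_j\in\R^N$ (possibly none) and exponents $p_j\in[2,2^*)$, and put
$$
\B(\xi)=|\xi|^2+\sum_j|b_j\cdot\xi|^{p_j}.
$$
The conditions on $A\in C^2(\R^N)$ and $g\in C(\R)$ are the following.

\medskip
\noindent$(A_1)$ $A(0)=0$, $\nabla A(0)=0$, and $D^2A\ge\lambda\,\mathrm{Id}$ for some $\lambda>0$.

\noindent$(A_2)$ $C^{-1}\B\le A\le C\B$ for some $C>0$.

\noindent$(g_1)$ $\lim_{s\to0}g(s)/s$ exists and belongs to $(-\infty,0)$.

\noindent$(g_2)$ $\limsup_{|s|\to\infty}g(s)/(|s|^{2^*-2}s)\le0$.

\noindent$(g_3)$ There are $\zeta_-<0<\zeta_+$ with $G(\zeta_\pm)>0$.
\medskip

A \emph{solution} is a bounded weak solution in the reflexive space
$$
X=\{u\in H^1(\R^N):\ b_j\cdot\nabla u\in L^{p_j}(\R^N)\mbox{ for all }j\},
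$$
and its energy is
$$
I(u)=\int_{\R^N}\big(A(\nabla u)-G(u)\big)\,dx .
$$

\begin{theorem}\label{T1}
Let $N\ge2$ and assume $(A_1)$--$(A_2)$ and $(g_1)$--$(g_3)$. Then $(P)$ has a positive solution, a negative solution, and infinitely many solutions with pairwise distinct energies.
\end{theorem}

In particular, the solutions are distinct modulo translations and any other symmetry of the energy. Every $C^2$ integrand with $A(0)=0$, $\nabla A(0)=0$ and $\lambda\,\mathrm{Id}\le D^2A\le C\,\mathrm{Id}$ is admissible. No uniqueness or nondegeneracy of ground states is assumed, and no Pohozaev identity for solutions is used. The conclusion fails for $N=1$, already for $-u''=u^3-u$. It also fails if $(g_3)$ is imposed on one side only, by the uniqueness theorem of \cite{Kw}. We do not prove that the energies are unbounded, and $(A_1)$ excludes operators that degenerate at $\nabla u=0$, such as \eqref{aniso} itself.

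The idea is as follows. After a normalization, two bumps at distance $d$ interact with an energy of about $e^{-d}$. They attract if their signs agree and repel otherwise. We let about $L^N$ bumps move on about $L$ concentric spheres of alternating signs. Only $O(L)$ bumps come within distance $d$ of the opposite sign, while every arrangement has about $L^N$ pairs of equal sign within distance $(1+\eps)d$. For very large $d$ the shorter distance wins, but for $d\approx\eps^{-1}\log L$ the larger number wins. This produces a minimax level that exceeds the energy of the separated bumps by an amount between two large negative powers of $L$. We prove no compactness at this level. It is in any case a sum of critical values, so we obtain very small nonzero integer combinations of critical values at many scales. Finitely many real numbers cannot have this property.

The balance of attraction and repulsion comes from \cite{MPW,AMPW}, and logarithmic spacing also appears in \cite{TW}. Families in which crowding lowers the energy go back to Bahri and Coron \cite{BC}. We use the scaling variable of \cite{Je,HIT}, weights in the manner of Agmon \cite{Ag}, and a relaxation of tails in the spirit of \cite{BT}. The last step is the elementary mechanism of linear independence criteria \cite{Ne}. A different arithmetic argument on sums of critical values is used for minimal surfaces in \cite{MN}.

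Section 2 contains the analytic lemmas and Section 3 a geometric construction. Theorem \ref{T1} is proved in Section 4 and applied to anisotropic problems in Section 5.

\section{Preliminary results}

Dividing $(P)$ by a constant and changing variables linearly, we may assume that
$$
D^2A(0)=\mathrm{Id},\qquad g(s)/s\to-1\ \mbox{ as }s\to0 .
$$
We truncate $g$ as in \cite{BL1}. Choose $\zeta_+$ with $g(\zeta_+)>0$. If $g$ has a first zero $s_+>\zeta_+$, set $g=0$ on $[s_+,\infty)$. Testing with $(u-s_+)^+$ shows that the new critical points satisfy $u\le s_+$. We do the same for $s<0$. Thus we may assume that $g(s)=o(|s|^{2^*-1})$ at infinity, and then $I\in C^1(X)$.

We write $u^+=u\vee0$, $u^-=u\wedge0$, $X^\pm=\{u\in X:\pm u\ge0\}$, $f(s)=g(s)+s$ and $e(u)=u^2+\B(\nabla u)$. The letters $c,C$ denote positive constants. Since $H^1\subset L^{p_j}$, multiplication by a bounded Lipschitz function is bounded on $X$. Convexity and $(A_2)$ give
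\begin{equation}\label{conv}
\nabla A(\xi)\cdot\xi\ge c\B(\xi),\qquad|\nabla A(\xi)\cdot\zeta|\le C\B(\xi)+C\B(\zeta).
\end{equation}
By rescaling $\zeta$, either constant in the last bound can be made small at the expense of the other. Moreover,
\begin{equation}\label{latt}
I(u\vee v)+I(u\wedge v)=I(u)+I(v).
\end{equation}
We shall use two standard facts. The first follows from $(A_1)$ and Vitali's theorem, and also holds with a compactly supported weight. The second is Stampacchia's truncation lemma.

\medskip
\noindent$(F_1)$ If $u_k\to u$ in $L^2$ and $\limsup\int A(\nabla u_k)\le\int A(\nabla u)<\infty$, then $u_k\to u$ in $X$.

\noindent$(F_2)$ Fix $r_*>\max\{2,2^*/(2^*-2)\}$. If $w\in H^1$ and $\|(w-t)^+\|_{H^1}^2\le\int F(w-t)^+$ for all $t\ge0$, then $w\le C(\|F\|_2+\|F\|_{r_*})$.
\medskip

The derivative of $I(u(e^{-t}\cdot))$ at $t=0$ is
$$
P(u)=NI(u)-\int\nabla A(\nabla u)\cdot\nabla u .
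$$
We call $(u_k)$ a \emph{$(PSP)$ sequence at level $\Lambda$} if $I(u_k)\to\Lambda$, $I'(u_k)\to0$ and $P(u_k)\to0$.

\begin{lemma}\label{split}
Let $(u_k)$ be a $(PSP)$ sequence at level $\Lambda>0$. There are nontrivial critical points $U_1,\dots,U_l$, with $1\le l\le C\Lambda$, and points $y_k^j$ such that, along a subsequence,
$$
u_k-\sum_jU_j(\cdot-y_k^j)\to0\ \mbox{ in }X,\qquad\Lambda=\sum_jI(U_j).
$$
\end{lemma}

\begin{proof}
We have $\int\nabla A(\nabla u_k)\cdot\nabla u_k\to N\Lambda$, so $\int\B(\nabla u_k)$ is bounded. Take $t>0$ with $-g(s)s\ge s^2/2$ for $|s|\le2t$. Let $h$ be Lipschitz, with $h(s)=s$ on $[-t,t]$, $h=0$ outside $[-2t,2t]$ and $0\le h(s)/s\le1$. Testing with $h(u_k)$ bounds $\|h(u_k)\|_2$, hence the measure of $\{t/2<|u_k|<t\}$. The Sobolev inequality in $W^{1,1}$, applied to $(|u_k|-t/2)^+\wedge(t/2)$, then bounds the measure of $\{|u_k|\ge t\}$. Poincar\'e's inequality now bounds $\|(|u_k|-t)^+\|_2$. So $(u_k)$ is bounded in $X$.

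If $\sup_y\int_{B_1(y)}u_k^2\to0$, then $\int f(u_k)u_k\to0$ by Lions' lemma \cite[Lemma 1.21]{Wi}, and $I'(u_k)u_k\to0$ gives $u_k\to0$ in $X$. Otherwise, after translations, $u_k\rightharpoonup U\ne0$. Testing with $\psi(u_k-U)$, where $0\le\psi\in C_c^\infty$, and using \eqref{conv}, we obtain $\int\psi\nabla A(\nabla u_k)\cdot\nabla(u_k-U)\to0$. By convexity and $(F_1)$, $u_k\to U$ locally in the norm of $X$. Hence $I'(U)=0$.

Choose $R_k\to\infty$ so slowly that $u_k-U\to0$ in this norm on $B_{4R_k}$. Let $\psi=1$ on $B_1$, with support in $B_2$, and put $v_k=(1-\psi(\cdot/R_k))u_k$. Then $u_k-v_k\to U$ in $X$, the norm of $v_k$ on $B_{4R_k}$ tends to zero, and $v_k=u_k$ outside $B_{2R_k}$. Splitting test functions by means of $\psi(\cdot/2R_k)$ gives $I'(v_k)\to0$. The functionals $I$ and $\int\nabla A(\nabla u)\cdot\nabla u$ split between $U$ and $v_k$, up to $o(1)$.

We repeat the argument with $v_k$. Each nontrivial critical point satisfies $\|U\|_{H^1}^2\le C\|U\|_{2^*}^{2^*}$, so $\|\nabla U\|_2\ge c$ by the Sobolev or Gagliardo--Nirenberg inequality. Therefore the process stops after at most $C\Lambda$ steps.
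\end{proof}

\begin{lemma}\label{def}
Let $S\subset X$. Suppose that no $(PSP)$ sequence at level $\Lambda$ satisfies $\dist(u_k(e^{t_k}\cdot),S)\to0$ with $t_k\to0$. Then for all small $\eps>0$ there is a homotopy $\eta_\tau:X\to X$, $\tau\in[0,1]$, starting at the identity, such that:
\begin{itemize}
\item $I(\eta_\tau u)$ is nonincreasing in $\tau$, and $\eta_\tau u=u$ if $I(u)<\Lambda-2\eps$;
\item $I(\eta_1u)\le\Lambda-\eps$ if $u\in S$ and $I(u)\le\Lambda+\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
The functional $J(t,u)=I(u(e^{-t}\cdot))$ is $C^1$ on $\R\times X$. For small $\eps$, the hypothesis gives $\|J'\|\ge8\sqrt\eps$ at all points within $2\sqrt\eps$ of $\{0\}\times S$ where $|J-\Lambda|\le2\eps$. The quantitative deformation lemma \cite[Lemma 2.3]{Wi} provides a deformation with the stated properties for $J$ and $\{0\}\times S$. Start it at $(0,u)$ and compose it with $(t,w)\mapsto w(e^{-t}\cdot)$.
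\end{proof}

\begin{lemma}\label{tails}
Every critical point is bounded and uniformly continuous. Moreover, let $\bar\kappa>1$.
\begin{itemize}
\item[(i)] A nontrivial critical point $U\ge0$ satisfies $ce^{-\bar\kappa|x|}\le U\le Ce^{-|x|/2}$.
\item[(ii)] There is a continuous map $v\mapsto\hat v$ of $X^+$ into itself with $\hat0=0$, $\hat v\ge v$ and
$$
I(\hat v)\le I(v)-c\|\hat v-v\|_2^2 .
$$
Each $U$ as in {\rm(i)} has a neighborhood in $X^+$ on which $\hat v\ge c_Ue^{-\bar\kappa|x|}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be a critical point. The Brezis--Kato iteration, with test functions $U(|U|\wedge t)^{2s}$, uses only $\nabla A(\xi)\cdot\xi\ge\lambda|\xi|^2$ and $g(s)s\le C|s|^{2^*}$. It gives $U\in L^r$ for $2\le r<\infty$. By $(F_2)$, applied to $\pm U$, the function $U$ is bounded. Applying $(F_2)$ to $U(\cdot+y)-U$, with $F=C(f(U(\cdot+y))-f(U))$, gives uniform continuity. In particular $U\to0$ at infinity.

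Let now $0\le U\ne0$. For small $t$, the function $w=te^{-(|x|-R)/2}$ satisfies $\dv\nabla A(\nabla w)\le w/2$ in $\{|x|>R\}$, for any $R\ge1$. Choosing $R$ with $U\le t$ there and testing with $(U-w)^+$, we get the upper bound in (i).

Fix $1<k<k'<\bar\kappa$ and $s_*>0$ such that $g(s)+k^2s\ge cs$ on $[0,s_*]$. Take a ball $B$, with center $y$, on which $\inf_BU>0$. Let $\omega$ be a smooth positive function equal to $|x-y|^{-N}e^{-k'|x-y|}$ outside $B$. There $\Delta\omega\ge k'^2\omega$ and $|\nabla\omega|+|D^2\omega|\le C\omega$. Hence, for all small $t>0$, the function $w=t\omega$ satisfies
$$
-\dv\nabla A(\nabla w)+k^2w\le C\mathbf 1_B,\qquad w\le s_*,\qquad w\le U/2\ \mbox{ on }B .
$$
Suppose that $z\in X^+$ satisfies $-\dv\nabla A(\nabla z)+k^2z\ge0$ against nonnegative test functions that vanish on $\{z\ge s_*\}$. Testing with $(w-z-\tau)^+$, $\tau\ge0$, and using $(F_2)$, we find
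\begin{equation}\label{comp}
w-z\le C\,|B\cap\{z<w\}|^{1/r_*}\quad\mbox{in }\R^N .
\end{equation}
With $z=U$ this gives $U\ge w$, which completes (i).

For $v\in X^+$, let $z=z(v)$ be the unique minimizer of $\int A(\nabla z)+k^2z^2/2$ under the constraint $z\ge v\wedge s_*$. By truncation $z\le s_*$, and $z$ is a supersolution as above. Put $\hat v=v\vee z$. If $v_j\to v$, the competitors $z(v)\vee(v_j\wedge s_*)$ converge to $z(v)$. So lower semicontinuity, uniqueness and $(F_1)$ give $z(v_j)\to z(v)$, and $v\mapsto\hat v$ is continuous. Since $v\wedge z$ is also a competitor, \eqref{latt} gives
$$
I(\hat v)-I(v)=I(z)-I(v\wedge z)\le-\int\!\!\int_{v\wedge z}^z(k^2s+g(s))\,ds\,dx\le-c\|\hat v-v\|_2^2 .
$$
Finally, $v<U/2$ on $B\cap\{z<w\}$, so the measure of this set tends to zero as $v\to U$. By \eqref{comp}, $z\ge w/2$ on $B$ when $v$ is near $U$. Applying \eqref{comp} again, with $w/2$ in place of $w$, we obtain $z\ge w/2$ everywhere.
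\end{proof}

For a general $A$, dilations need not give an optimal path through a solution, as they do in \cite{JT}. We use maxima and minima of translates instead.

\begin{lemma}\label{path}
Let $U\ge0$ be a nontrivial critical point, $\bar\kappa>1$ and $r>0$. There are $c,C$ such that for every $\eps>0$ some $\gamma\in C([-1,1],X)$ satisfies $\|\gamma(-1)\|\le r$, $I(\gamma(1))\le-1$, and
$$
I(\gamma(s))\le I(U)+\eps,\qquad ce^{-\bar\kappa|x|}\le\gamma(s)\le Ce^{-|x|/2}\qquad\mbox{for all }s.
$$
\end{lemma}

\begin{proof}
Assume that $U(0)=s_1:=\max U$. For $T\ge2$ and $\tau\le1$, choose a $\tau$-dense sequence $y_0=0,y_1,\dots,y_k$ in $\overline B_T$ with $|y_{j+1}-y_j|\le\tau$. Set
$$
V_j=\max_{i\le j}U(\cdot-y_i),\qquad W_j=\min_{i\le j}U(\cdot-y_i).
$$
Since $\nabla A$ is monotone, Kato's inequality shows that each $V_j$ is a subsolution and each $W_j$ a supersolution of $(P)$. By convexity,
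\begin{equation}\label{sub}
\int A(\nabla v)\le\int A(\nabla w)+\int g(v)(v-w)
\end{equation}
whenever $v$ is a subsolution and $w\le v$, or $v$ is a supersolution and $w\ge v$. Below, $o(1)$ refers to $\tau\to0$ with $T$ fixed. As $U$ and $g|_{[0,s_1]}$ are uniformly continuous, \eqref{sub} gives
\begin{equation}\label{step}
I(V_{j+1})\le I(V_j)+o(1)\int(V_{j+1}-V_j),
\end{equation}
uniformly in $j$. By convexity of $A$, the same bound holds on the segment from $V_j$ to $V_{j+1}$. The integrals add up to $\int(V_k-U)\le C_T$. The same argument applies to the $W_j$. So $I\le I(U)+o(1)$ on the polygonal path through $W_k,\dots,W_1,U,V_1,\dots,V_k$. The pointwise bounds follow from Lemma \ref{tails}, with constants depending on $T$ only. It remains to choose $T$.

We have $W_k\le w:=Ce^{-(|x|+T)/2}$, and \eqref{sub} with this $w$ shows that $\|W_k\|\le r$ for large $T$. Next,
$$
V_k\ge s_1-o(1)\ \mbox{ on }\overline B_T,\qquad V_k\le Ce^{-(|x|-T)/2}.
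$$
Using \eqref{sub} with $w=(s_1-o(1))\min\{1,(T-|x|)^+\}$, we get
$$
I(V_k)\le-G(s_1)|B_T|+CT^{N-1}+o(1).
$$
So it is enough to show that $G(s_1)>0$. Otherwise $G$ attains its maximum over $[0,s_1]$ at some $s_0<s_1$, and $g(s_0)=0$. The functions $V_j\vee s_0$ are subsolutions, and \eqref{step} holds for them with $G-G(s_0)\le0$ in place of $G$. Hence $\int|\nabla(V_k\vee s_0)|^2\le C+o(1)$, with $C$ independent of $T$. But $V_k\vee s_0$ drops by $(s_1-s_0)/2$ between $|x|=T$ and $|x|=T+C$, so this integral is at least $cT^{N-1}$. As $N\ge2$, this is a contradiction for large $T$.
\end{proof}

Let $I_+$ be the functional obtained by setting $g(s)=-s$ for $s<0$. Its critical points are the nonnegative critical points of $I$, and Lemmas \ref{split} and \ref{def} apply to it. Let $m_+$ be the infimum of $\max I_+$ over paths from $0$ to $\{I_+<0\}$. By $(g_1)$ and $(g_3)$, $0<m_+<\infty$. Lemma \ref{def} gives a $(PSP)$ sequence for $I_+$ at level $m_+$. By Lemma \ref{path}, every nontrivial critical point of $I_+$ has energy at least $m_+$. So $l=1$ in Lemma \ref{split}, and every such sequence has a subsequence converging, after translations, to an element of
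$$
\mathcal K^+=\{U\in X^+:\ I'(U)=0,\ I(U)=m_+,\ P(U)=0\}.
$$
In particular, $(P)$ has a positive solution with energy $m_+$. Define
$$
b(v)=\int\frac{x}{1+|x|}\,v^2\,dx,\qquad K^+=\{U\in\mathcal K^+:\ b(U)=0\}.
$$
Since $b(U(\cdot-y))\cdot y/|y|\to\|U\|_2^2$ as $|y|\to\infty$, the set $K^+$ is compact, and it is nonempty by Brouwer's theorem.

\begin{lemma}\label{pin}
Fix the map $v\mapsto\hat v$ of Lemma \ref{tails}, and let $\beta>0$. There are $\beta'>0$ and a continuous function $a_+:X^+\to\R$ such that:
\begin{itemize}
\item[(i)] $a_+<0$ near $0$, and $a_+(v)>0$ if $I(v)<0$;
\item[(ii)] if $a_+(v)=0$, then $I(\hat v)\ge m_+$;
\item[(iii)] if $a_+(v)=0$, $b(v)=0$ and $I(v)\le m_++\beta'$, then $\dist(v,K^+)<\beta$.
\end{itemize}
\end{lemma}

\begin{proof}
There is $\beta_1>0$ such that the conditions
$$
b(v)=0,\qquad m_+\le I(\hat v)\le I(v)\le m_++\beta_1,\qquad\dist(\hat v,\mathcal K^+)<\beta_1
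$$
imply $\dist(v,K^+)<\beta$. Indeed, take $v_k$ satisfying them with $\beta_1=1/k$. Along a subsequence, $\hat v_k(\cdot+y_k)\to U\in\mathcal K^+$. Then $v_k(\cdot+y_k)\to U$ in $L^2$ by Lemma \ref{tails}(ii). Since $0\le v_k\le\hat v_k$, also $\int G(v_k)\to\int G(U)$, and $(F_1)$ gives convergence in $X$. The condition $b(v_k)=0$ bounds $y_k$, so $v_k$ accumulates at $K^+$.

Apply Lemma \ref{def} to $I_+$, the level $m_+$ and $S=\{\dist(\cdot,\mathcal K^+)\ge\beta_1\}$, obtaining $\eps$ and $\eta$. Let $O$ be the component of $0$ in $\{I_+<m_+\}$. Then $I_+\ge0$ on $O$ and $I_+=m_+$ on $\partial O$. Put
$$
a_+(v)=\dist(\eta_1\hat v,O)-\dist(\eta_1\hat v,X\setminus O),\qquad\beta'=\min\{\eps,\beta_1\}.
$$
Since $\eta$ does not increase $I_+$, (i) holds. If $a_+(v)=0$, then $I_+(\eta_1\hat v)=m_+$, which gives (ii). If moreover $I(v)\le m_++\beta'$, then $\hat v\notin S$, and (iii) follows.
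\end{proof}

The hypotheses are invariant under $u\mapsto-u$, with $A(-\xi)$ and $-g(-s)$ in place of $A$ and $g$. So we also have $m_-$, $K^-$, $a_-$, the map $\hat v$ and the paths $\gamma$ for negative functions. The last lemma of this section gives the cost of a cutoff, with an almost sharp exponent.

\begin{lemma}\label{cut}
Let $1/2<\kappa<1$. There is a nondecreasing Lipschitz function $\Phi:\R\to(0,1]$, with
$$
\Phi=1\mbox{ on }[0,\infty),\qquad\Phi(-2)\le\tfrac12,\qquad\Phi'\le2\Phi,\qquad\Phi(t)\le Ce^{2\kappa t},
$$
that has the following property. If $Y\subset\R^N$ is finite, $\rho>0$ and $\phi=\Phi(\dist(\cdot,Y)-\rho)$, then
\begin{equation}\label{cut1}
I((1-\phi)u)\le I(u)-c\int\phi\,e(u)+C\int\phi|u|^{2^*}\qquad\mbox{for all }u\in X .
\end{equation}
In particular, if $\chi_\rho(x)=1-\Phi(|x|-\rho)$ and $|v|\le C_0e^{-|x|/2}$, then
\begin{equation}\label{cut2}
I(\chi_\rho v)\le I(v)-c\int(1-\chi_\rho)e(v)+C(C_0)e^{-2\kappa\rho}.
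\end{equation}
\end{lemma}

\begin{proof}
Fix $\kappa<\kappa_1<\kappa_2<1$. For all $s\in\R$, $\xi\in\R^N$ and $\phi\in(0,1]$,
\begin{gather}
G(s)-G((1-\phi)s)\le-\kappa_2\phi(1-\phi/2)s^2+C\phi|s|^{2^*},\label{c1}\\
2\kappa|s||\nabla A(\xi)|\le\kappa_1\big(\nabla A(\xi)\cdot\xi+s^2\big)+C|s|^{2^*}.\label{c2}
\end{gather}
The first bound follows from $g(s)s\le-\kappa_2s^2+C|s|^{2^*}$. The second follows for small $|\xi|$ from $\nabla A(\xi)=\xi+o(|\xi|)$. For the other $\xi$ it follows from \eqref{conv}, because $\nabla A(\xi)\cdot\xi$ is then bounded away from zero.

Write $s=u(x)$, $\xi=\nabla u(x)$, $\zeta=\nabla\phi(x)$ and $\xi'=(1-\phi)\xi-s\zeta$. If $|\zeta|\le\phi/2$, convexity gives
$$
A(\xi')-A(\xi)\le-\phi A(\xi)+\phi A(-s\zeta/\phi)\le\phi\big(-A(\xi)+s^2/6+C|s|^{2^*}\big).
$$
If $|\zeta|\le2\kappa\phi$ and $\phi\le\phi_0<1$, convexity and \eqref{c2} give
\begin{align*}
A(\xi')-A(\xi)&\le-\frac{\nabla A(\xi')\cdot(\phi\xi'+s\zeta)}{1-\phi}\\
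&\le\frac{\phi}{1-\phi}\big(-(1-\kappa_1)\nabla A(\xi')\cdot\xi'+\kappa_1s^2+C|s|^{2^*}\big),
\end{align*}
and $\B(\xi)\le C(\B(\xi')+s^2+|s|^{2^*})$. Choose $\phi_0$ with $\kappa_1/(1-\phi_0)<\kappa_2(1-\phi_0/2)$. In both cases, adding \eqref{c1} gives the pointwise form of \eqref{cut1}. So we define $\Phi$ on $(-\infty,0]$ by $\Phi(0)=1$, with $\Phi'=\Phi/2$ where $\Phi>\phi_0$ and $\Phi'=2\kappa\Phi$ where $\Phi<\phi_0$. For \eqref{cut2}, the last term of \eqref{cut1} is absorbed outside a fixed ball, and $\phi\le Ce^{-2\kappa\rho}$ inside it.
\end{proof}

\section{A geometric construction}

In this section we build the configurations that will link with the concentric spheres. All trees are finite and have a root $0$. We write $i'$ for the parent of a vertex $i$ and $|i|$ for its generation. Two vertices are \emph{comparable} if one is an ancestor of the other.

Let $\varrho$ be the packing density in $\R^{N-1}$. That is, the largest subset of a cube of side $\ell$ with mutual distances at least $1$ has $(\varrho+o(1))\ell^{N-1}$ points as $\ell\to\infty$. Let $\omega_N=|S^{N-1}|$. Since large spheres are locally almost flat, a subset of a sphere of radius $R$ with mutual distances at least $1$ has at most
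\begin{equation}\label{pack}
(\varrho+o(1))\,\omega_NR^{N-1}
\end{equation}
points as $R\to\infty$.

\begin{lemma}\label{flat}
Given $\delta\in(0,1)$, there are $\eps_0\in(0,1/4)$ and $C_0$ with the following property. If $\Omega\subset\R^{N-1}$ is a compact convex neighborhood of $0$ and $L$ is large, there are a tree and points $z_i\in L\Omega$, with $z_0=0$, such that:
\begin{itemize}
\item[(i)] $|z_i-z_{i'}|\le1-\eps_0$, and of any two consecutive edges one has $z_i=z_{i'}$;
\item[(ii)] $|z_i-z_j|\ge1+\eps_0$ if $i$ and $j$ are not comparable;
\item[(iii)] there are at most $C_0L\diam\Omega$ generations, and the number of leaves lies between $(1-\delta)\varrho|\Omega|L^{N-1}$ and $C_0|\Omega|L^{N-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a cube $Q$ of side $\ell\ge2$ and a set $Z\subset Q$ with mutual distances larger than $1$ and $\#Z\ge(1-\delta/2)\varrho(\ell+3/2)^{N-1}$. Choose $w_1,\dots,w_J\in Q$, with steps at most $3/4$, so that each $z\in Z$ is at distance less than $1$ from some $w_j$, and no distance $|z-w_j|$ equals $1$. Make $w_{j+1}$ the parent of $w_j$. The parent of $z\in Z$ is the first $w_j$ with $|z-w_j|<1$. In this tree the edges are shorter than $1$, and vertices that are not comparable are more than $1$ apart. As the tree is finite, this fixes $\eps_0$.

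Place a copy of the tree in each of the translates $Q+(\ell+3/2)\mathbb Z^{N-1}$ that lies in $L\Omega$. We call these translates cells. They are separated by slabs of width $3/2$. We join the trees by induction over rectangular blocks of translates, keeping the tree of a block inside the intersection of $L\Omega$ with the convex hull of the block. The root of such a tree can be moved to any point of this convex set, by adding a path of ancestors with steps at most $3/4$.

Given a block, split it along a slab, as evenly as possible across its longest side. If only one half contains cells, keep its tree. Otherwise, the segment joining the centers of a cell in each half crosses the middle of the slab at a point $z$, and $B_1(z)\subset L\Omega$ by convexity. Move the two roots to $z\pm\frac34\nu$, where $\nu$ is the unit normal of the slab, and give them the common parent $z$. Vertices from different halves are at least $3/2$ apart, so (ii) is preserved.

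Each step adds a number of generations proportional to the diameter of the block, and these diameters decrease geometrically. Starting from a block that covers $L\Omega$ and finally moving the root to $0$, we obtain (iii). To complete (i), replace each vertex by two vertices at the same point, one the parent of the other.
\end{proof}

Suppose now that each vertex $i\ne0$ of a tree carries a unit vector $\theta_i\in\R^N$ and a vector $v_i\perp\theta_i$ with $|v_i|<1$. A \emph{realization} of the tree is a family of points $x_i\in\R^N$ with
\begin{equation}\label{real}
x_i=x_{i'}+v_i+t_i\theta_i,\qquad t_i\ge\tau_i:=\sqrt{1-|v_i|^2}.
\end{equation}
Thus $|x_i-x_{i'}|\ge1$, with equality exactly when $t_i=\tau_i$. Let $k_j$ be the number of vertices of generation $j$.

\begin{lemma}\label{tree}
Given $\delta\in(0,1)$, there are $\eps_0>0$ and $C$ such that for every large integer $L$ there is such a tree, with all leaves in generation $\bar L=\lfloor(1+\delta)L\rfloor$, satisfying:

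\smallskip
\noindent$(T_1)$ $k_j\le C$ for $j\le L$, $k_j\le CL^{N-1}$ for all $j$, and $k_j\ge(1-\delta)\varrho\,\omega_NL^{N-1}$ for $(1+\delta/2)L\le j\le\bar L$.

\noindent$(T_2)$ In every realization, distinct nonadjacent vertices are at least $1+\eps_0$ apart.

\noindent$(T_3)$ In every realization, $(x_{i'}-x_0)\cdot\theta_i\ge0$ for all $i\neq0$.

\noindent$(T_4)$ For each $x\in\R^N$ there is a path from the root to a leaf along which $\theta_i\cdot x\ge0$.
\end{lemma}

\begin{proof}
Bisect the $2N$ faces of $[-1,1]^N$ repeatedly, running cyclically through their coordinate directions. For each box obtained, let $\Cc$ be the closed cone over it and $\theta_\Cc$ the unit vector pointing to its center. On the box, each coordinate either ranges over $[-1,1]$ or has constant sign. Hence
\begin{equation}\label{acute}
\theta_\Cc\cdot x\ge0\quad\mbox{for }x\in\Cc .
\end{equation}
We stop when all the sets $\Omega_\Cc=\{z\perp\theta_\Cc:\theta_\Cc+z\in\Cc\}$ of the last stage have diameter at most $\delta/(4C_0)$, with $C_0$ from Lemma \ref{flat}. Central projection onto the sphere decreases area, so $\sum|\Omega_\Cc|\ge\omega_N$. For each cone we construct a tree that satisfies $(T_2)$, $(T_3)$ and
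\begin{equation}\label{incone}
\theta_i\in\Cc,\qquad x_i-x_0\in\Cc\quad\mbox{in every realization}.
\end{equation}

For a cone of the last stage, take a path of $L$ edges with $v_i=0$, followed by the tree of Lemma \ref{flat} for $\Omega_\Cc$, with $v_i=z_i-z_{i'}$. Prolong its leaves by paths with $v_i=0$, whose lengths will be fixed at the end. Put $\theta_i=\theta_\Cc$ throughout. Properties $(T_3)$ and \eqref{incone} are clear. For vertices that are not comparable, $(T_2)$ follows from Lemma \ref{flat}(ii). For comparable ones, it holds because two consecutive edges advance by at least $1+\sqrt{1-(1-\eps_0)^2}\ge1+\eps_0$ in the direction $\theta_\Cc$.

Suppose next that $\Cc$ is bisected into $\Cc_\pm=\Cc\cap\{\pm\nu\cdot x\ge0\}$, where $|\nu|=1$ and $\nu\perp\theta_\Cc$. Take an integer $H\ge1$ with $H\theta_\Cc\pm\frac34\nu\in\Cc$. Start with a path of $H$ edges with $v_i=0$. To its end attach the roots of the trees of $\Cc_\pm$, by two edges with $v_i=\pm\frac34\nu$. All new edges have direction $\theta_\Cc$. Then \eqref{incone} holds. By \eqref{acute}, each new edge that leads to the tree of $\Cc_\pm$ has nonnegative scalar product with all of $\Cc_\pm$. This gives $(T_3)$.

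For $(T_2)$, the two subtrees are separated by a slab of width $3/2$. Consider a new vertex and a nonadjacent descendant. If two new edges lie between them, they differ by at least $1+\sqrt7/4$ in the direction $\theta_\Cc$. Otherwise their difference is a sum of two vectors of length at least $1$ with nonnegative scalar product, so it has length at least $\sqrt2$.

Finally, attach the trees of the $2N$ faces to a common root, by edges with $v_i=0$ in the directions $\pm e_k$. The tree of the face $\{x_k=\pm1\}$ lies, relative to the root, in $\{\pm x_k\ge1+|x_l|\mbox{ for all }l\ne k\}$. These sets are at least $\sqrt2$ apart, and $(T_2)$ and $(T_3)$ follow as before. For $(T_4)$, follow the cones that contain $x$ and use \eqref{acute}.

The joining steps add a number of vertices independent of $L$. So, before being prolonged, all leaves have generation at most $L+\delta L/4+C\le(1+\delta/2)L$. Prolonging them to generation $\bar L$ gives $(T_1)$.
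\end{proof}

\section{Proof of Theorem \ref{T1}}

The theorem will follow from the next proposition.

\begin{proposition}\label{main}
For every $q\ge N$ there are $q'>q$ and $C$ with the following property. For every large integer $L$ there are integers $0\le n_\pm\le CL^N$ and a $(PSP)$ sequence at a level $\Lambda$ such that
$$
L^{-q'}\le\Lambda-n_+m_+-n_-m_-\le L^{-q}.
$$
\end{proposition}

\begin{proof}
Put $D=2q+4$, $\eps_1=1/(4D)$ and $\delta=\eps_1/10$. Take the tree of Lemma \ref{tree}, where we may assume $\eps_0\le\eps_1$. It has $n\le CL^N$ vertices. Give the vertex $i$ the sign $\sigma_i=(-1)^{|i|}$, let $n_\pm$ be the number of vertices of each sign, and put $M=n_+m_++n_-m_-$. Set
\begin{gather*}
\alpha=\eps_0/4,\qquad\kappa=1-\alpha,\qquad\bar\kappa=1+\alpha,\\
d_1=D\log L,\qquad d_2=\frac{N+1}{\alpha}\log L,\qquad d_3=3d_2,\\
\rho=\tfrac12(1+\eps_0)d_2,\qquad\mu=L^{-1/2}e^{-\bar\kappa d_2}=:L^{-q'}.
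\end{gather*}
Then $d_2\ge48d_1$, $\kappa(1+\eps_0)\ge1+2\alpha$ and $\bar\kappa(1+\eps_1)\le\kappa+2\eps_1$. Hence
\begin{equation}\label{par}
L^Ne^{-2\kappa\rho}=o(\mu),\qquad e^{-\bar\kappa(1+\eps_1)d_1}\ge L^{-1/2}e^{-\kappa d_1}.
\end{equation}
We use the lemmas of Section 2 with these $\kappa$ and $\bar\kappa$. All constants below are independent of $L$, and $o(\cdot)$ refers to $L\to\infty$.

Let $\mathcal D$ be the set of realizations \eqref{real}, dilated by the factor $d_2$. It is parametrized by $x_0$ and the $t_i$, so it has dimension $N+n-1$. On its boundary, $|x_i-x_{i'}|=d_2$ for some $i$. By $(T_2)$, the balls $B_\rho(x_i)$ belonging to vertices of the same sign are disjoint. For $u\in X$ and $\mathbf x\in\mathcal D$, define
\begin{gather*}
u_i=\chi_\rho\,u^{\sigma_i}(\cdot+x_i),\qquad\phi^\sigma=\Phi\big(\dist(\cdot,\{x_i:\sigma_i=\sigma\})-\rho\big),\\
E(u,\mathbf x)=\sum_{\sigma=\pm}\int\phi^\sigma e(u^\sigma),\qquad\Psi(u,\mathbf x)=\big(a_{\sigma_i}(u_i),\,b(u_i)\big)_i\in\R^{n(N+1)} .
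\end{gather*}
Here $a_\pm$ are given by Lemma \ref{pin} for a small $\beta$, fixed in the next proof. Consider the conditions
\begin{equation}\label{O}
E(u,\mathbf x)\le\beta^2,\qquad\dist(u_i,K^{\sigma_i})\le\beta\quad\mbox{for all }i .
\end{equation}
Let $\mathcal O$ be the open set of pairs $(u,\mathbf x)$ for which all these inequalities are strict and $\mathbf x\notin\partial\mathcal D$.

\begin{claim}\label{low}
If $\Psi(u,\mathbf x)=0$ and \eqref{O} holds, then $I(u)\ge M-\mu$. If moreover $(u,\mathbf x)\notin\mathcal O$, then $I(u)\ge M+2\mu$.
\end{claim}

\begin{proof}
Divide $\R^N$ into unit cubes $Q$. The values of $\phi^\sigma$ on a cube are comparable, so one of two cases occurs. If $\phi^\sigma\ge c$ on $Q$, then $\|u^\sigma\|_{H^1(Q)}\le C\beta$. If $\phi^\sigma\le1/2$ on $Q$, then $Q$ lies in one ball $B_\rho(x_i)$ with $\sigma_i=\sigma$, and $\|u^\sigma\|_{H^1(Q)}\le C\|u_i\|_{H^1(Q-x_i)}$. Since $K^\sigma$ is compact, these norms are bounded. They are at most $C\beta$, except on $C_\beta n$ cubes at bounded distance from the $x_i$, where $\phi^\sigma\le C_\beta e^{-2\kappa\rho}$. The Sobolev inequality on each cube gives
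$$
\int\phi^\sigma|u^\sigma|^{2^*}\le C\beta^{2^*-2}\int\phi^\sigma e(u^\sigma)+C_\beta ne^{-2\kappa\rho}.
$$
We fix $\beta$ so small that the first term on the right is absorbed in \eqref{cut1}. We also require that, for $v\in X^\pm$ within $\beta$ of $K^\pm$, we have $|\hat v|\ge ce^{-\bar\kappa|x|}$ and $\|v\|_{L^2(B_R)}\ge c$ for a fixed $R$. This is possible by Lemma \ref{tails} and compactness.

Since $I(u)=I(u^+)+I(u^-)$, we deduce from \eqref{cut1} and \eqref{par} that
\begin{equation}\label{lb}
I(u)\ge\sum_iI(u_i)+cE(u,\mathbf x)-o(\mu).
\end{equation}
By Lemmas \ref{tails}(ii) and \ref{pin}(ii), $I(u_i)\ge m_{\sigma_i}+c\|\hat u_i-u_i\|_2^2$. This proves the first assertion.

If equality holds somewhere in \eqref{O}, then the right side of \eqref{lb} exceeds $M$ by a fixed amount, because of the term $cE$ or of Lemma \ref{pin}(iii). If $\mathbf x\in\partial\mathcal D$, two points $x_i,x_{i'}$ of opposite signs are at distance $d_2$. At each point of the unit ball around their midpoint, one of $u_i(\cdot-x_i)$ and $u_{i'}(\cdot-x_{i'})$ vanishes. On the same ball, both $|\hat u_i(\cdot-x_i)|$ and $|\hat u_{i'}(\cdot-x_{i'})|$ are at least $ce^{-\bar\kappa d_2/2}$. Hence $I(u)\ge M+ce^{-\bar\kappa d_2}-o(\mu)\ge M+2\mu$.
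\end{proof}

We now define the test functions. Let $\gamma_\pm$ be paths from Lemma \ref{path} through elements of $K^\pm$, with $\eps=L^{-N-1}\mu$. We take $r$ so small that $I(\gamma_\pm(-1))\le m_\pm/2$, and that $a_\pm<0$ on every translate of $\gamma_\pm(-1)$ multiplied by two translated cutoffs of the form $\chi_t$. The pointwise bounds for $\gamma_\pm$ do not depend on $L$. Let $R_0,R_1$ be large constants, fixed below, and put
$$
\ell_j=j\quad(j\le L),\qquad\ell_j=L+2(j-L)\quad(j>L).
$$
Let $\mathcal M$ be the set of families $(\omega_i,s_i)$, indexed by the vertices, with distinct $\omega_i\in\R^N$, $|\omega_i|=\ell_{|i|}$ and $s_i\in(-1,1)$. We identify families that differ by a permutation preserving generations. Then $\mathcal M$ is a manifold of dimension $(N-1)(n-1)+n$, so
$$
\dim\mathcal M+\dim\mathcal D=n(N+1).
$$
Let $\mathcal Q$ be the relatively open subset of $[d_1,d_3]\times\mathcal M$ on which the points $y_i=d\,\omega_i$ are more than $R_0$ apart. On $\mathcal Q$ define
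\begin{gather*}
r_i=\min\{d/2,\rho-R_1\}\ \mbox{ if }|i|\le L,\qquad r_i=\min\{d,\rho-R_1\}\ \mbox{ if }|i|>L,\\
w_i=\big(\chi_{r_i}\gamma_{\sigma_i}(s_i)\big)(\cdot-y_i),\qquad h_0=\max_{\sigma_i=+}w_i+\min_{\sigma_i=-}w_i .
\end{gather*}
Bumps of opposite signs do not overlap, and $h_0:\mathcal Q\to X$ is continuous.

\begin{claim}\label{up}
We have $I(h_0)\le M+L^{-q}$ on $\mathcal Q$, and $I(h_0)\le M+\mu$ when $d=d_3$. Moreover, $I(h_0)\le M-2\mu$ when $d=d_1$, and also outside a compact subset of $\mathcal Q$.
\end{claim}

\begin{proof}
By \eqref{cut2}, $(T_1)$ and \eqref{par}, the total cost of the cutoffs is at most
$$
CLe^{-\kappa d}+CL^Ne^{-2\kappa d}+o(\mu)\le CLe^{-\kappa d}+o(\mu).
$$
Order the bumps, and add them one at a time using \eqref{latt}. Adding a positive bump $w_i$ changes the energy by $I(w_i)-I(w_i\wedge w)$, where $w$ is the maximum of the earlier positive bumps. We fix $R_0$ so large that $w_i\wedge w\le Ce^{-R_0/4}$ lies in the range where $-G(s)\ge s^2/4$. Then $I(w_i\wedge w)\ge\frac14\|w_i\wedge w\|_2^2$. If an earlier $y_l$ of the same generation has $|y_i-y_l|\le2r_i-6$, integration over the unit ball around the midpoint gives
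$$
I(w_i\wedge w)\ge ce^{-\bar\kappa|y_i-y_l|}.
$$
The same holds for negative bumps. Choosing one such $l$ for each $i$ that has one, we get
\begin{equation}\label{ub}
I(h_0)\le\sum_iI(\gamma_{\sigma_i}(s_i))+CLe^{-\kappa d}+o(\mu)-c\sum_ie^{-\bar\kappa|y_i-y_l|}.
\end{equation}
The first sum is at most $M+o(\mu)$, and the first two assertions follow. If some $|s_i|$ is close to $1$, or two points are closer than $R_0+1$, then \eqref{ub} is below $M$ by a fixed amount. The remaining parameters lie in a compact subset of $\mathcal Q$.

Finally, let $d=d_1$ and $(1+\delta/2)L\le j\le\bar L$. The points of generation $j$ with no earlier point of that generation within $(1+\eps_1)d_1$ are $(1+\eps_1)d_1$-separated. They lie on a sphere of radius at most $(1+2\delta)Ld_1$. Since $(1+2\delta)/(1+\eps_1)<1-\delta$, it follows from \eqref{pack} and $(T_1)$ that at least $cL^{N-1}$ points of generation $j$ do have such an earlier point. There are at least $cL$ of these generations. By \eqref{par} and \eqref{ub},
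$$
I(h_0)\le M+\big(CL-cL^{N-1/2}\big)e^{-\kappa d_1}+o(\mu)\le M-2\mu,
$$
because $N\ge2$.
\end{proof}

Let $\Gamma$ be the set of continuous maps $h:\mathcal Q\to X$ that agree with $h_0$ wherever $I(h_0)\le M+\mu$, and put
$$
\Lambda=\inf_{h\in\Gamma}\sup_{\mathcal Q}I\circ h\le M+L^{-q}.
$$

\begin{claim}\label{link}
$\Lambda\ge M+2\mu$.
\end{claim}

\begin{proof}
We use the Brouwer degree modulo $2$. It is defined for a continuous map with compact zero set, from an open subset of a manifold to a Euclidean space of the same dimension. It is invariant under homotopies with compact zero set, also when the domain varies.

Suppose that $h\in\Gamma$ and $\sup I\circ h<M+2\mu$. Consider the map $(p,\mathbf x)\mapsto\Psi(h(p),\mathbf x)$ on
$$
\mathcal W=\{(p,\mathbf x)\in\mathcal Q\times\mathcal D:\ (h(p),\mathbf x)\in\mathcal O\}
$$
as a homotopy in $d$. At a zero, $I(h(p))\ge M-\mu$ by Claim \ref{low}. By Claim \ref{up}, $p$ then lies in a compact subset of $\mathcal Q$, and $d\ne d_1$. The points $x_i$ are bounded, because $h(p)$ ranges over a compact set and $\|u_i\|_{L^2(B_R)}\ge c$. A limit of zeros satisfies \eqref{O}, so it belongs to $\mathcal W$ by Claim \ref{low}. Thus the zero set is compact, and the degree at $d=d_3$ is $0$. We now show that this degree is $1$.

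Let $d=d_3$, so that $h=h_0$ and all $r_i=\rho-R_1$. Let $\mathcal W'$ be the set of pairs $(p,\mathbf x)$ for which the bumps can be relabeled, preserving signs, so that $|y_i-x_i|<R_1$ for all $i$. The relabeling is unique, and we use it from now on. On the closure of $\mathcal W'$, points $y_i$ of equal sign are at least $d_2-2R_1$ apart and $|x_i-x_{i'}|\ge d_3-2R_1>d_2$. So this closure stays away from $\partial\mathcal D$ and from the constraint involving $R_0$. On it we have $u_i=\chi_\rho\,w_i(\cdot+x_i)$.

For $R_1$ large, $\mathcal W$ and $\mathcal W'$ contain the same zeros. Indeed, on $\mathcal W$ we have $\|u_i\|_{L^2(B_R)}\ge c$. By the decay of $\gamma_\pm$, each $x_i$ is then within $R_1$ of a bump of its sign, and different $x_i$ use different bumps. Conversely, at a zero in $\mathcal W'$, Lemma \ref{pin}(ii) and two applications of \eqref{cut2} give
$$
m_{\sigma_i}\le I(u_i)\le m_{\sigma_i}+L^{-N-1}\mu+Ce^{-2\kappa\rho}-c\int(1-\chi_\rho)\,e(w_i(\cdot+x_i)).
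$$
Summing over $i$ yields $E=o(\mu)$, and Lemma \ref{pin}(iii) shows that the zero lies in $\mathcal W$.

On the boundary of $\mathcal W'$, either some $s_i=\pm1$ or some $|y_i-x_i|=R_1$. In the first case $\pm a_{\sigma_i}(u_i)>0$, by Lemma \ref{pin}(i) and \eqref{cut2}. In the second case $b(u_i)\cdot(y_i-x_i)>0$, by the two-sided bounds for $\gamma_\pm$, if we fix $R_1$ large. So a linear homotopy shows that the degree equals that of the map
$$
(p,\mathbf x)\mapsto(s_i,\ y_i-x_i)_i\quad\mbox{on }\mathcal W'.
$$

A zero of this map is an element $\mathbf x\in\mathcal D$ with exactly $k_j$ points, of sign $(-1)^j$, on the sphere of radius $d_3\ell_j$, for each $j$. Let $j(i)$ be the index of the sphere containing $x_i$. If $x_{i'}\cdot\theta_i\ge0$, then $|x_i|\ge|x_{i'}|-d_2$. As $j(i)\ne j(i')$ and $d_3>d_2$, this forces $j(i)>j(i')$. By $(T_3)$, and $(T_4)$ with $x=x_0$, this happens along a path of length $\bar L$. Hence $j(0)=0$, that is, $x_0=0$. By $(T_3)$ it then happens along every edge, so $j(i)\ge|i|$. Since $\sum j(i)=\sum|i|$, we get $j(i)=|i|$.

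Now $t\mapsto|x_{i'}+d_2(v_i+t\theta_i)|$ has positive derivative for $t\ge\tau_i$. At $t=\tau_i$ its value is at most $|x_{i'}|+d_2<d_3\ell_{|i|}$. So the parameters $t_i$ are determined one after another, uniquely and transversally. There is exactly one zero, and it is nondegenerate. The degree is $1$, a contradiction.
\end{proof}

Since $\Lambda>M+\mu$, Lemma \ref{def} with $S=X$ provides a $(PSP)$ sequence at level $\Lambda$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The positive and negative solutions were found in Section 2, and all critical points are bounded. Suppose that the nontrivial critical points have only finitely many energies, and list them as a vector $\mathbf e\in\R^k$. The numbers $m_\pm$ are among its entries. Define
$$
q_1=N,\qquad q_{j+1}=q_j'+k(N+1)+1\quad(1\le j\le k),
$$
with $q_j'$ given by Proposition \ref{main}. By that proposition and Lemma \ref{split}, for every large $L$ there are $z_1,\dots,z_{k+1}\in\mathbb Z^k$, with entries at most $L^{N+1}$ in absolute value, such that
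$$
L^{-q_j'}\le z_j\cdot\mathbf e\le L^{-q_j}.
$$
These vectors are linearly dependent. By Cramer's rule, $\sum\lambda_jz_j=0$ for integers $\lambda_j$, not all zero, with $|\lambda_j|\le k!\,L^{k(N+1)}$. If $j$ is the first index with $\lambda_j\ne0$, then
$$
L^{-q_j'}\le|\lambda_j\,z_j\cdot\mathbf e|\le\sum_{i>j}|\lambda_i|L^{-q_i}\le k\,k!\,L^{-q_j'-1}.
$$
This is impossible for large $L$.
\end{proof}

\section{Multiplicity of solutions for a class of anisotropic problems}

Let $\tau>0$ and $p_1,\dots,p_N\in[2,2^*)$. When $N=2$, any exponents $p_i\ge2$ are allowed. We consider the two usual nondegenerate forms of \eqref{aniso},
$$
-\sum_{i=1}^N\partial_i\Big(\big(\tau+|\partial_iu|^2\big)^{\frac{p_i-2}2}\partial_iu\Big)=g(u)\quad\mbox{in }\R^N \eqno{(P_1)}
$$
and
$$
-\tau\Delta u-\sum_{i=1}^N\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big)=g(u)\quad\mbox{in }\R^N. \eqno{(P_2)}
$$
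When the $p_i$ are distinct, these operators are not homogeneous and have no continuous group of rotations.

\begin{theorem}
Assume $(g_1)$--$(g_3)$. For every $\tau>0$, each of the problems $(P_1)$ and $(P_2)$ has infinitely many bounded solutions $u\in H^1(\R^N)$, with $\partial_iu\in L^{p_i}(\R^N)$ for all $i$, whose energies are pairwise distinct.
\end{theorem}

\begin{proof}
Both problems have the form $(P)$ with $A(\xi)=\sum_iA_i(\xi_i)$, where
$$
A_i(t)=\frac{(\tau+t^2)^{p_i/2}-\tau^{p_i/2}}{p_i}\qquad\mbox{and}\qquad A_i(t)=\frac{\tau t^2}2+\frac{|t|^{p_i}}{p_i},
$$
respectively. In each case $A_i\in C^2(\R)$, $A_i(0)=A_i'(0)=0$, $A_i''$ is bounded below by a positive constant, and $A_i(t)$ is comparable to $t^2+|t|^{p_i}$. So $(A_1)$ and $(A_2)$ hold with $b_i=e_i$, and Theorem \ref{T1} applies.
\end{proof}

\end{document}
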